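\documentclass[letterpaper,11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\CUT}{CUT}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\viol}{viol}
\newcommand{\sxc}{\xc_{\rm psd}}

\newtheorem{prop}{Proposition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{obs}[prop]{Observation}
\newtheorem{thm}[prop]{Theorem}

\begin{document}

\begin{center}\LARGE Extended Formulations for Cut Polytopes on Surfaces.
\\[\baselineskip]
\large Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Barahona (1993) gave extended formulations of polynomial size for the cut polytopes of planar graphs. On other surfaces one can build formulations by gluing simplices along separators, using the projected faces property of Margot (1994). For graphs with $N$ vertices these have size $2^{O(\sqrt N)}$.

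We show that gluing is close to the best possible method. On every closed surface other than the sphere there are $N$-vertex graphs whose cut polytopes need size $2^{\Omega(\sqrt N/\log^2N)}$, even in semidefinite formulations. The toroidal grids are examples, although Pfaffian methods find their maximum cuts in polynomial time for polynomially bounded weights. The same lower bound holds for a planar graph with a single additional edge.
\end{abstract}

\section{Introduction}

Barahona \cite{Ba}, building on his work with Mahjoub \cite{BM}, showed that the cut polytope of a planar graph has an extended formulation of polynomial size. Margot \cite{FM} gave a general way to compose formulations of small polytopes into a formulation of a large one. Conforti and Pashkovich \cite{CP} proved that this works for every composition rule exactly when the pieces have the projected faces property.

Composition applies to the cut polytope of any graph, but its price is exponential in the size of the separators. This paper asks whether a better method exists for graphs that are close to planar.
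\smallskip

Let $G=(V,E)$ be a graph. An assignment of \emph{spins} $\sigma\in\{\pm1\}^V$ determines a cut, with incidence vector $x_{uv}=(1-\sigma_u\sigma_v)/2$. The \emph{cut polytope} $\CUT(G)\subseteq\R^E$ is the convex hull of these vectors.

For a polytope $P$, let $\xc(P)$ be the least number of inequalities in a linear system whose solution set projects onto $P$. Let $\sxc(P)$ be the least $r$ such that $P$ is an affine image of an affine section of the cone of positive semidefinite $r\times r$ matrices. Then $\sxc(P)\le\xc(P)$. Logarithms have base two.
\smallskip

We address the following problem:
\begin{equation}\label{prob}
\text{\parbox{.83\textwidth}{\it Fix a closed surface. Do the cut polytopes of the graphs embedded in it have extended formulations of polynomial size?}}
\end{equation}
There are reasons to expect a positive answer. Gerards \cite{Ge} obtained one for perfect matching polytopes on every fixed surface. Galluccio, Loebl and Vondr\'ak \cite{GLV} compute maximum cuts on every fixed surface in polynomial time, for integer weights of polynomial magnitude. The torus is also important in practice: ground states of spin glasses with periodic boundary conditions are computed by linear programming over the cut polytopes of toroidal grids \cite{LJRR}.

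Exponential lower bounds are known for the cut polytope of the complete graph, both for linear \cite{FMPTW} and for semidefinite formulations \cite{LRS}. Closest to \eqref{prob} are the linear bounds of Avis and Tiwary \cite{AT} and of Aboulker et al.\ \cite{AFHMS}. They concern a planar graph with an extra vertex adjacent to all the others. Such graphs have unbounded genus, and maximum cut is NP-hard on them. For problems with efficient algorithms, exponential bounds are known for perfect matchings in the complete graph, linear \cite{Ro} and recently semidefinite \cite{OA}, and for bipartite matchings with a parity constraint \cite{JSY}. To our knowledge, no superpolynomial lower bound was known for cut polytopes on any fixed surface.

We prove the following:

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $L$ and $N$,
\begin{enumerate}[a)]
\item the toroidal grid satisfies $\sxc(\CUT(C_L\square C_L))\ge 2^{cL/\log^2L}$;
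\item some graph $G$ with at most $N$ vertices embeds in the projective plane and satisfies $\sxc(\CUT(G))\ge 2^{c\sqrt N/\log^2N}$;
\item some graph $G$ with at most $N$ vertices becomes planar when one edge is deleted and satisfies $\sxc(\CUT(G))\ge 2^{c\sqrt N/\log^2N}$.
\end{enumerate}
\end{thm}

Toroidal graphs embed in every orientable surface of positive genus, and projective-planar graphs embed in every nonorientable surface. So the answer to \eqref{prob} is positive for the sphere only. On each other surface, the largest value of $\xc$ or of $\sxc$ for $N$ vertices lies between $2^{\Omega(\sqrt N/\log^2N)}$ and $2^{O(\sqrt N)}$. We do not close the logarithmic gap in the exponent.

Section~\ref{sec:composition} recalls the upper bound and some basic operations. Section~\ref{sec:inequality} constructs an inequality that is valid because of a count modulo four, and shows that its slack encodes a hard system of parity equations. Section~\ref{sec:squares} proves that a random restriction of a semidefinite factorization is close to a sum of squares of low degree. Section~\ref{sec:proof} combines the two to prove Theorem~\ref{thm:main}, and Section~\ref{sec:minors} turns to minor-closed classes.

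The use of Tseitin's parity equations for slack matrices follows G\"o\"os, Jain and Watson \cite{GJW}. The strategy of restricting at random and testing against a pseudo-density is that of \cite{CLRS} and \cite{LRS}. We need a new restriction theorem, because an instance cannot be planted at arbitrary positions in an embedded graph.

\section{Cut Polytopes and Composition}\label{sec:composition}

\subsection{Gluing Simplices}

A projection of polytopes has the \emph{projected faces property} if it maps every face to a face. This holds whenever the image is a simplex and vertices go to vertices. For two such projections onto the same simplex, Margot's theorem \cite{FM,CP} says that the two linear systems together describe the convex hull of the pairs of vertices with equal images.

Take a tree decomposition of $G$ of width $\omega$ with at most $|V|$ bags. For each bag take the simplex of probability distributions on its spins, and require adjacent bags to have the same marginal on their intersection. By Margot's theorem, applied bag by bag, this is an extended formulation. It gives the known bound
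\[
\xc(\CUT(G))\le 2^{\omega+1}|V|\,.
\]
Graphs with $N$ vertices on a fixed surface have treewidth $O(\sqrt N)$ \cite{GHT}, which gives the upper bound stated above.

\subsection{Minors and Switching}

Deleting an edge projects the cut polytope, and contracting an edge passes to a face. Hence $\sxc(\CUT(G))$ does not increase under taking minors. A \emph{model} of $H$ in $G$ assigns disjoint connected \emph{branch sets} to the vertices of $H$, so that adjacent vertices receive adjacent sets.

An \emph{energy} on $G$ is an affine function of the cut vector, viewed as a function $F(\sigma)$ of the spins. Nonnegative energies are the slacks of valid inequalities. If $F$ is a nonnegative energy and $y\in\{\pm1\}^V$, then so is its \emph{switching} $\sigma\mapsto F(y\sigma)$, where the product is coordinatewise.

\subsection{Factorizations}

The next lemma is the factorization theorem of \cite{FMPTW,GPT}, with a standard normalization in the spirit of \cite{BDP}.

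\begin{lem}\label{lem:factor}
For some $r\le\sxc(\CUT(G))+1$ there are positive semidefinite $r\times r$ matrices $A(\sigma)$, and $C_F$ for each nonnegative energy $F$, such that
\[
F(\sigma)=\langle A(\sigma),C_F\rangle,\qquad \tr A(\sigma)\le r,\qquad \tr C_F\le\max F\,.
\]
\end{lem}
\begin{proof}
By \cite{GPT}, the slack matrix of the facets has a positive semidefinite factorization of order $\sxc(\CUT(G))$. Every nonnegative energy is a nonnegative combination of facet slacks and the constant $1$, so one more dimension gives the identity.

Restrict all matrices to the sum of the ranges of the $A(\sigma)$. Choose $A_0$ of maximum determinant in the convex hull of the $A(\sigma)$. After a change of basis we have $A_0=I$. Optimality gives $\tr(A(\sigma)-I)\le0$, and $\tr C_F=\langle A_0,C_F\rangle$ is an average of values of $F$.
\end{proof}

\section{An Inequality Based on Counting Modulo Four}\label{sec:inequality}

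Let $n$ be a large multiple of three. Take a cubic graph $X=(V_X,E_X)$ with $n$ edges such that $|\delta(U)|\ge\theta|U|$ whenever $|U|\le|V_X|/2$. Such graphs exist for an absolute constant $\theta>0$ \cite{Bo}. Fix charges $c_v\in\{0,1\}$ with odd sum. For $w\in\{0,1\}^{E_X}$, let $\viol(w)$ be the number of vertices $v$ with $w(\delta(v))\not\equiv c_v \pmod 2$.

Although $\viol(w)\ge1$ for all $w$, squares of low degree cannot certify this. The following lemma is due to Grigoriev \cite{Gr}, and we include its proof. Expectations are over uniform $w$.

\begin{lem}\label{lem:tseitin}
Let $\alpha=\theta/13$. There is a function $D:\{0,1\}^{E_X}\to[-2^n,2^n]$ with $\E D=1$ and $\E[D\viol]=0$, such that $\E[Dg^2]\ge0$ for every polynomial $g$ of degree at most $\alpha n$.
\end{lem}
\begin{proof}
Put $\chi_S(w)=(-1)^{w(S)}$. Call $U\subseteq V_X$ \emph{small} if $|U|<|V_X|/4$, and let
\[
D=\sum_{U\text{ small}}(-1)^{c(U)}\chi_{\delta(U)}\,.
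\]
Distinct small sets have distinct cuts. Thus $\E D=1$ and $\E[D\chi_{\delta(v)}]=(-1)^{c_v}$, and the latter gives $\E[D\viol]=0$.

By expansion, every cut with at most $2\alpha n$ edges has a small shore. Call two edge sets of size at most $\alpha n$ equivalent if their symmetric difference is a cut. For inequivalent sets $S,S'$ we have $\E[D\chi_S\chi_{S'}]=0$. In each class fix $S_0$, and write its members as $S=S_0\triangle\delta(U_S)$ with $U_S$ small. The set $U_S\triangle U_{S'}$ is a shore of $S\triangle S'$ with fewer than $|V_X|/2$ vertices, so it is the small shore. Therefore $\E[D\chi_S\chi_{S'}]=(-1)^{c(U_S)}(-1)^{c(U_{S'})}$. The matrix of these expectations is block diagonal with positive semidefinite blocks.
\end{proof}

We now realize $\viol-1$ as the slack of a valid inequality. Put $M=n+|V_X|$. Take the plane grid with vertices $(i,t)$, where $0\le i\le4M$ is the column and $0\le t\le h$ is the row. The height $h$ is chosen below. The top row consists of the vertices $p_i=(i,0)$. Let $x_{i,t}$ be the variable of the edge between $(i-1,t)$ and $(i,t)$. We call $(x_{1,t},\dots,x_{4M,t})$ the \emph{word} in row $t$, and write $\nu_t$ for its number of ones.

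Each vertical edge will be either a \emph{gate} or \emph{rigid}. The first and last columns are rigid, and no square contains two gates. We complete the grid to a graph $H$ by adding rigid edges in one of four ways.
\begin{itemize}
\item[(J)] Add $p_ip_{4M-i}$ for $0\le i<2M$, and add $p_0p_{2M}$. Without the last edge, $H$ is planar.
\item[(P)] Add $p_ip_{i+2M}$ for $0\le i<2M$, and add $p_0p_{4M}$. The last edge and the top row bound a face, and the other new edges can be drawn through a crosscap in this face. So $H$ is projective-planar.
\item[(T)] Place the grid in $C_\ell\square C_\ell$, where $\ell=h+4M+2$, and add the following disjoint rigid paths. For $0\le i<2M$, go from $p_i$ up to row $-(i+1)$, left around the torus to column $4M-i$, and down to $p_{4M-i}$. From $p_{2M}$, go up around the torus to row $h+1$, left to column $0$, and up to $(0,h)$.
\item[(V)] Add $p_ip_{i+2}$ for all $0\le i\le4M-2$ with $i\not\equiv3\pmod4$. This case is used only in Section~\ref{sec:minors}.
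\end{itemize}
A cut of $H$ is \emph{admissible} if it contains no rigid edge. Every admissible cut satisfies
\begin{equation}\label{eq:four}
\nu_0\equiv0\pmod 4\,.
\end{equation}
Indeed, in the first three cases $p_0$ and $p_{2M}$ have equal spins, so the first half of the top word has an even number of ones. The second half is a copy or a mirror image of the first. In case (V), the top word consists of groups of four equal entries.

\begin{prop}\label{prop:base}
In each of the four cases one can choose $h=O(n)$, the gates, an affine function $f$ on $\R^{E(H)}$ with $|f|=O(n^2)$ on the unit cube, and functions $\phi_v:\{0,1\}^{E_X}\to\{\pm1\}$ for $v\in V(H)$, so that
\begin{enumerate}[(i)]
\item $f$ is nonnegative on all admissible cuts;
\item each $\phi_v$ depends on at most six coordinates, and $\phi_{p_i}\equiv1$ for even $i$;
\item for every $w$, the spins $\phi_v(w)$ define an admissible cut on which $f$ equals $\viol(w)-1$.
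\end{enumerate}
\end{prop}
\begin{proof}
We first define $f$ for an arbitrary placement of the gates. A gate $g$ between $(i,t)$ and $(i,t+1)$ will have a direction $\epsilon_g\in\{\pm1\}$. Put $\Delta_1=x_{i,t+1}-x_{i,t}$ and $\Delta_2=x_{i+1,t+1}-x_{i+1,t}$, and define the \emph{cost}
\[
d_g=x_g+\epsilon_g(\Delta_1-\Delta_2)/2\,.
\]
Consider an admissible cut. It meets each square in an even number of edges. So if $x_g=0$, then $\Delta_1=\Delta_2=d_g=0$. If $x_g=1$, then $\Delta_1,\Delta_2\in\{\pm1\}$, and $d_g$ is $1$ when they are equal and is $0$ or $2$ otherwise. In all cases $d_g\ge|\Delta_1+\Delta_2|/2$. Entries of the word that are not next to a gate do not change. Hence $\sum_gd_g\ge|\nu_h-\nu_0|/2$.

Divide the $4M$ positions into $2M$ consecutive \emph{pairs}, and divide these into $|V_X|$ consecutive groups of five pairs, one group for each vertex of $X$. Let $x^*$ be the word whose group for $v$ starts with $2+c_v$ pairs of ones and is zero afterwards. Its number of ones $\nu^*$ is $2$ modulo $4$. Define
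\[
f=\sum_gd_g+\frac12\sum_{i:\,x^*_i=0}x_{i,h}+\frac12\sum_{i:\,x^*_i=1}(1-x_{i,h})-1\,.
\]
On an admissible cut, \eqref{eq:four} gives $f\ge|\nu_0-\nu^*|/2-1\ge0$. This proves (i).

Next we place the gates. Depending on its direction, a gate can turn $10$ into $01$, or $01$ into $10$, at cost zero. So two successive gates in one column, with opposite directions, allow us either to keep or to exchange two adjacent entries at cost zero. For a \emph{window} of $q$ consecutive positions, bubble sort then gives a fixed arrangement of gates that can carry out any permutation of its entries at cost zero. The arrangement uses $O(q^2)$ rows and only the interior columns of the window, so disjoint windows can be treated in parallel.

Add a loop at each vertex of $X$, which brings the number of edges to $M$. Give each original edge $e$ the value $w_e$. Give the loop at $v$ the value $1$ if $w(\delta(v))\le1$, and $0$ otherwise. The values of the five edge ends at $v$ add up to $2$ or $3$. Their sum is $2+c_v$ exactly when $w(\delta(v))\equiv c_v\pmod 2$.

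In the top word, assign one pair to each edge end, and write the value of the edge in both entries of the pair. The two ends of an edge receive pairs in mirror positions in cases (J) and (T), pairs at distance $M$ in case (P), and the two pairs of a group of four entries in case (V).

Any permutation of $2M$ items can be carried out in $2M$ rounds of disjoint adjacent transpositions. Using windows of two pairs, we bring the five ends at each vertex $v$ into the group of $v$. This routing does not depend on $w$. In one last round we sort each group so that its ones come first. Inside each window we choose the exchanges as a function of its contents only. In total $h=O(n)$ rows are used.

For these words define
\[
\phi_{(i,t)}(w)=(-1)^{x_{1,t}+\dots+x_{i,t}}\,,
\]
and in case (T) give each added path the common spin of its ends. An exchange alters only the spin in the column of its gate, and the top word was chosen so that no added edge is cut. So the cut is admissible. All gates have cost zero, and the bottom word differs from $x^*$ in exactly two entries for each violated vertex. This proves (iii).

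Between rounds the two entries of every pair are equal, so the spins in even columns are $1$. During a round, a spin therefore depends only on the contents of its own window, or of its own pair if it lies in no window. A pair depends on at most three coordinates of $w$, and each group in the last round depends on three. This proves (ii).
\end{proof}

\begin{remark}
A gate plays the role of the comparators in the formulations of Kaibel and Pashkovich \cite{KP}. Once the rigid edges are contracted, its cost is a nonnegative combination of the slacks of two triangle inequalities. Nonplanarity is used only in \eqref{eq:four}.
\end{remark}

\section{Random Restrictions and Sums of Squares}\label{sec:squares}

In this section matrices are real, $\|\cdot\|$ is the Frobenius norm, and $1<p\le2$. We use three standard facts \cite{Bh}. The map $Z\mapsto\tr Z^p$ is convex on positive semidefinite matrices. The map $Z\mapsto Z^a$ preserves the semidefinite order for $0\le a\le1$ and reverses it for $-1\le a\le0$. Derivatives of matrix functions are given, in an eigenbasis, by divided differences.

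\begin{lem}\label{lem:twopoint}
Let $\Gamma_+,\Gamma_-$ be positive semidefinite and let $\lambda\ge1$. Put $\Gamma_0=(\Gamma_++\Gamma_-)/2$, and define $P,Q$ by $P\pm Q=\Gamma_\pm^{1/2}$. Then
\[
\tr(P^2+\lambda Q^2)^p\le\tr\Gamma_0^p+\frac{16\lambda^2}{p-1}\,J,\qquad\text{where }
J=\frac{\tr\Gamma_+^p+\tr\Gamma_-^p}{2}-\tr\Gamma_0^p\,.
\]
\end{lem}
\begin{proof}
By continuity we may assume that $\Gamma_\pm$ are positive definite. Put $\Delta=(\Gamma_+-\Gamma_-)/2$ and $\Gamma_t=\Gamma_0+t\Delta$ for $|t|\le1$. Then $(1-|t|)\Gamma_0\preceq\Gamma_t\preceq2\Gamma_0$. The same inequalities hold for the positive definite operators $\mathcal L_t:Z\mapsto\Gamma_tZ+Z\Gamma_t$ on symmetric matrices. Hence $\psi(t)=\langle\Delta,\mathcal L_t^{p-2}\Delta\rangle$ satisfies
\begin{equation}\label{eq:psi}
\psi(0)/2\le\psi(t)\le(1-|t|)^{p-2}\psi(0)\,.
\end{equation}

In an eigenbasis of $\Gamma_t$, with eigenvalues $\mu_i$, we have $\psi(t)=\sum_{i,j}(\mu_i+\mu_j)^{p-2}\Delta_{ij}^2$ and
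\[
\frac{d^2}{dt^2}\tr\Gamma_t^p=p\sum_{i,j}\frac{\mu_i^{p-1}-\mu_j^{p-1}}{\mu_i-\mu_j}\,\Delta_{ij}^2\ge p(p-1)\psi(t)\,.
\]
Here the quotient is read as a derivative when $\mu_i=\mu_j$, and the inequality is the mean value theorem. With \eqref{eq:psi} we obtain $J\ge p(p-1)\psi(0)/4$.

Let $Z_t$ be the derivative of $\Gamma_t^{1/2}$. In the same basis its entries are $\Delta_{ij}/(\sqrt{\mu_i}+\sqrt{\mu_j})$, so $\langle Z_t,\mathcal L_t^{p-1}Z_t\rangle\le\psi(t)$. For the norm given by $|Z|^2=\langle Z,\mathcal L_0^{p-1}Z\rangle$, it follows that
\[
|Z_t|^2\le(1-|t|)^{1-p}\psi(t)\le\frac{\psi(0)}{1-|t|}\,.
\]
Since $Q=\frac12\int_{-1}^1Z_t\,dt$, we get $|Q|\le2\sqrt{\psi(0)}$. Therefore
\[
\tr(\Gamma_0^{p-1}Q^2)\le|Q|^2\le4\psi(0)\le\frac{16J}{p(p-1)}\,.
\]

Finally, $P^2+Q^2=\Gamma_0$, and $P^2+uQ^2\preceq\lambda\Gamma_0$ for $1\le u\le\lambda$. So on this interval
\[
\frac d{du}\tr(P^2+uQ^2)^p=p\tr\big((P^2+uQ^2)^{p-1}Q^2\big)\le p\lambda\tr(\Gamma_0^{p-1}Q^2)\,.
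\]
Integrating from $1$ to $\lambda$ finishes the proof.
\end{proof}

Chen and Tropp \cite{CT} proved that the matrix $\varphi$-entropy is subadditive for $\varphi(t)=t^p$ with $1\le p\le2$. For a positive semidefinite matrix $Z$ that is a function of two independent random variables $\xi_1,\xi_2$, their theorem reads
\begin{equation}\label{eq:CT}
\E\tr\big(\E[Z\mid\xi_1]\big)^p+\E\tr\big(\E[Z\mid\xi_2]\big)^p\le\E\tr Z^p+\tr(\E Z)^p\,.
\end{equation}
The usual proof of Shearer's inequality turns this into the next lemma.

\begin{lem}\label{lem:shearer}
Let $\Gamma$ be a positive semidefinite matrix depending on uniform spins $\sigma\in\{\pm1\}^B$. For $S\subseteq B$ put $e(S)=\E\tr(\E[\Gamma\mid\sigma_S])^p$. If a random set $R\subseteq B$ contains each element with probability at most $\gamma$, then
\[
\E_R\,e(R)-e(\emptyset)\le\gamma\,\big(e(B)-e(\emptyset)\big)\,.
\]
\end{lem}
\begin{proof}
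Let $S\subseteq S'$ and $u\notin S'$. Condition on $\sigma_S$ and apply \eqref{eq:CT} to $Z=\E[\Gamma\mid\sigma_{S'\cup\{u\}}]$, with $\xi_1=\sigma_u$ and $\xi_2=\sigma_{S'\setminus S}$. Together with convexity this gives
\[
0\le e(S\cup\{u\})-e(S)\le e(S'\cup\{u\})-e(S')\,.
\]
Order $B$, and let $a_u\ge0$ be the increase of $e$ when $u$ is added to the set of all its predecessors. Then $e(R)-e(\emptyset)\le\sum_{u\in R}a_u$, while $\sum_{u\in B}a_u=e(B)-e(\emptyset)$.
\end{proof}

Let a finite set $B$ be partitioned into \emph{blocks} $B_1,\dots,B_b$. A sequence $R$ of random sets $R_j\subseteq B_j$ is \emph{$\gamma$-spread} if
\[
\Pr[u\in R_j\mid R_1,\dots,R_{j-1}]\le\gamma\qquad\text{for all $j$ and all $u\in B_j$}.
\]
The sets need not be independent. This will allow us to make them touch each other in a graph.

Let $y\in\{\pm1\}^B$ be uniform and independent of $R$. For a matrix-valued function $A$ on $\{\pm1\}^B$ and for $z\in\{\pm1\}^b$, define
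\[
A_{R,y}(z)=\E_\sigma\big[A(\sigma)\ \big|\ \sigma_u=y_uz_j\text{ for all $j$ and all $u\in R_j$}\big]\,.
\]
We write $z_S=\prod_{j\in S}z_j$.

\begin{thm}\label{thm:squares}
Let $b\ge2$ and $\lambda\ge4$, and let $R$ be $\gamma$-spread with $\gamma\le1/(16\lambda^2\log b)$. Suppose that each $A(\sigma)$ is a positive semidefinite $r\times r$ matrix of trace at most $r$. Then there are matrices $T_S$ for $S\subseteq\{1,\dots,b\}$, depending on $R$ and $y$, such that $T(z)=\sum_Sz_ST_S$ satisfies $T(z)^\top T(z)=A_{R,y}(z)$ for all $z$, and
\[
\E_{R,y}\sum_{|S|>m}\|T_S\|^2\le r^2(2/\lambda)^m\qquad\text{for every integer }m\ge0\,.
\]
\end{thm}
\begin{proof}
Put $p=1+1/\log b$. Define $V_0=I_r$ and
\[
V_j=\begin{pmatrix}V_{j-1}\\ \lambda^{-1/2}z_jV_{j-1}\end{pmatrix}.
\]
We construct positive semidefinite matrices $\Gamma^{(j)}$ of order $2^jr$, starting with $\Gamma^{(0)}=A$. The matrix $\Gamma^{(j)}$ depends on $R$ and $y$ in the first $j$ blocks and on $\sigma$ in the remaining blocks, but not on $z$. We maintain two properties:
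\begin{enumerate}[(i)]
\item $V_j^\top\Gamma^{(j)}V_j$ is the average of $A$ over the spins in the first $j$ blocks, subject to $\sigma_u=y_uz_i$ for $i\le j$ and $u\in R_i$;
\item $\E\tr(\Gamma^{(j)})^p\le r^p$.
\end{enumerate}
Both hold for $j=0$.

For the step, fix $R$ and $y$ in the blocks before $B_j$, and fix $\sigma$ in the blocks after it. Then $\Gamma^{(j-1)}$ is a function of the spins in $B_j$. Let $\Gamma_\pm$ be its average subject to $\sigma=\pm y$ on $R_j$. With $P,Q$ as in Lemma~\ref{lem:twopoint}, put
\[
\Gamma^{(j)}=\begin{pmatrix}P&\sqrt\lambda\,Q\end{pmatrix}^{\!\top}\begin{pmatrix}P&\sqrt\lambda\,Q\end{pmatrix}.
\]
Then $V_j^\top\Gamma^{(j)}V_j=V_{j-1}^\top(P+z_jQ)^2V_{j-1}$, which proves (i).

The nonzero eigenvalues of $\Gamma^{(j)}$ are those of $P^2+\lambda Q^2$. So Lemma~\ref{lem:twopoint}, with $C=16\lambda^2\log b$, gives
\[
\tr(\Gamma^{(j)})^p\le C\,\frac{\tr\Gamma_+^p+\tr\Gamma_-^p}{2}-(C-1)\tr\Big(\frac{\Gamma_++\Gamma_-}2\Big)^p.
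\]
Let $e$ be the set function of Lemma~\ref{lem:shearer} for $\Gamma^{(j-1)}$ on $B_j$. Averaged over $y$ in $B_j$, each of $\tr\Gamma_\pm^p$ becomes $e(R_j)$, and by convexity the last trace becomes at least $e(\emptyset)$. Now average over $R_j$. By Lemma~\ref{lem:shearer}, the right-hand side becomes at most
\[
e(\emptyset)+C\gamma\big(e(B_j)-e(\emptyset)\big)\le e(B_j)\,.
\]
Averaging over the fixed data proves (ii).

Write $\Gamma=\Gamma^{(b)}$. The matrix $V_b$ consists of the pieces $\lambda^{-|S|/2}z_SI_r$, one for each $S$. Split $\Gamma^{1/2}$ accordingly into groups $\Theta_S$ of $r$ columns, and put $T_S=\lambda^{-|S|/2}\Theta_S$. Then $T(z)=\Gamma^{1/2}V_b$, so (i) gives the required identity.

The sum $\sum_{|S|=i}\|\Theta_S\|^2$ consists of at most $rb^i$ diagonal entries of $\Gamma$. The $p$-th powers of all diagonal entries add up to at most $\tr\Gamma^p$. By H\"older's inequality and $b^{p-1}=2$,
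\[
\sum_{|S|=i}\|\Theta_S\|^2\le(rb^i)^{1-1/p}(\tr\Gamma^p)^{1/p}\le r2^i(\tr\Gamma^p)^{1/p}\,.
\]
By (ii), the last factor has expectation at most $r$. The expectation in the theorem is thus at most $r^2\sum_{i>m}(2/\lambda)^i\le r^2(2/\lambda)^m$.
\end{proof}

\section{Lower Bounds Based on Random Minors}\label{sec:proof}

We first show that a graph is hard if it contains $H$ as a well-spread random minor. Fix the constant $\lambda=2\cdot32^{7/\alpha}$, with $\alpha$ from Lemma~\ref{lem:tseitin}, and put
\[
k=\lceil144\lambda^2\log n\rceil\,.
\]

\begin{prop}\label{prop:criterion}
Let $H$ be one of the graphs of Proposition~\ref{prop:base}. Let $G$ have at most $n^3$ vertices, partitioned into a set $B_0$ and nonempty blocks $B_1,\dots,B_b$ with $b\ge2$. Let $R_1,\dots,R_b$ be $(3/k)$-spread. Suppose that for every outcome $R$ there is a model of $H$ in $G$ in which
\begin{enumerate}[(i)]
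\item every branch set is a union of sets $R_j$ and of vertices of $B_0$;
\item vertices of $B_0$ occur only in branch sets of vertices $p_i$ with $i$ even.
\end{enumerate}
Then $\sxc(\CUT(G))\ge2^n$, provided that $n$ is sufficiently large.
\end{prop}
\begin{proof}
Suppose not, and take the factorization of Lemma~\ref{lem:factor}, so that $r\le2^n$. Fix the spins in $B_0$ to be $1$, and apply Theorem~\ref{thm:squares} to $A$ as a function of the other spins. This is allowed because $3/k\le1/(16\lambda^2\log b)$.

For an outcome $R$, represent each edge of $H$ by an edge of $G$ between the corresponding branch sets, and substitute the variables of the representatives into $f$. Let $K_0$ be the maximum of $|f|$ on the unit cube. Add $K_0$ times the number of cut edges that lie inside a branch set or represent a rigid edge. The resulting energy $F_R$ is nonnegative. Indeed, if none of these edges is cut, the spins induce an admissible cut of $H$, and otherwise the added term is at least $K_0$. Also $\max F_R\le K$ for some $K=O(n^8)$ independent of $R$.

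Let $\epsilon\in\{\pm1\}^b$ be uniform and independent of $R$ and $y$. Let $F$ be the switching of $F_R$ by the signs $y_u\epsilon_j$ for $u\in B_j$, $j\ge1$, and by $1$ on $B_0$. Put $z_j(w)=\phi_v(w)$ if $R_j$ is part of the branch set of $v$, and $z_j(w)=1$ if $R_j$ is unused.

Suppose that $\sigma=1$ on $B_0$ and that $\sigma_u=y_u\epsilon_jz_j(w)$ for all $j$ and $u\in R_j$. Then the switched spins equal $\phi_v(w)$ on the branch set of each $v$, so $F(\sigma)=\viol(w)-1$. Averaging over all such $\sigma$ gives
\begin{equation}\label{eq:slack}
\viol(w)-1=\langle A_{R,y}(\epsilon z(w)),C_F\rangle=\|g(w)\|^2,\qquad g(w)=T(\epsilon z(w))\,C_F^{1/2}\,.
\end{equation}

Let $m=\lfloor\alpha n/6\rfloor$, which is at least $\alpha n/7$ for large $n$. Write $g=g_0+g_1$, where $g_0$ collects the terms of $T$ with $|S|\le m$. Each $z_j(w)$ depends on at most six coordinates, so the entries of $g_0$ have degree at most $\alpha n$ in $w$. By Lemma~\ref{lem:tseitin} and \eqref{eq:slack},
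\[
\E_w\big[D\|g_0\|^2\big]\ge0\qquad\text{and}\qquad\E_w\big[D\|g\|^2\big]=-1\,.
\]
Moreover $|D|\le2^n$ and $\|g\|^2\le n$, and $\|g\|^2-\|g_0\|^2=2\langle g,g_1\rangle-\|g_1\|^2$. Let $\eta^2$ be the expectation of $\|g_1\|^2$ over $R$, $y$, $\epsilon$ and $w$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:eta}
1\le2^n\big(2\sqrt n\,\eta+\eta^2\big)\,.
\end{equation}

On the other hand, for fixed $R$, $y$ and $w$ the vector $\epsilon z(w)$ is uniform. By $\tr C_F\le K$, Parseval's identity and Theorem~\ref{thm:squares},
\[
\eta^2\le K\,\E_{R,y}\sum_{|S|>m}\|T_S\|^2\le Kr^2\,32^{-n}\le K\,8^{-n}\,.
\]
This contradicts \eqref{eq:eta} for large $n$.
\end{proof}

It remains to produce spread models without leaving the surface. Let $H_0$ be an embedded graph of maximum degree at most four. Its \emph{blow-up} has a $k^2\times k^2$ grid $B_v$ for each vertex $v$, and a $k^2\times k^2$ grid $B_e$ for each edge $e$. For $e=uv$, the left and right sides of $B_e$ are joined by perfect matchings to a side of $B_u$ and a side of $B_v$. Different edges at a vertex use different sides.

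We choose the sides and the matchings according to the embedding, by thickening each vertex to a square and each edge to a band. So the blow-up embeds in the same surface as $H_0$.

\begin{lem}\label{lem:blowup}
The blocks of the blow-up, with the vertex blocks listed first, have $(3/k)$-spread subsets $R_v$, $R_e$ with the following properties. All of them are connected, $R_v$ meets every side of $B_v$, and for $e=uv$ the set $R_e$ is adjacent to both $R_u$ and $R_v$.
\end{lem}
\begin{proof}
Divide the rows of $B_v$ into $k$ groups of $k$ consecutive rows, and divide the columns in the same way. Let $R_v$ be the union of a random group of rows and a random group of columns, chosen independently for each $v$. This set is connected and has at least $k$ vertices on every side. It contains any given vertex with probability at most $2/k$.

Now let $e=uv$. At least $k$ rows of $B_e$ have their left end matched to $R_u$, and at least $k$ have their right end matched to $R_v$. Choose one row of each kind and one column uniformly at random, using fresh randomness, and let $R_e$ be their union. Given all earlier choices, it contains any given vertex with probability at most $2/k+1/k^2$.
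\end{proof}

We can now prove Theorem~\ref{thm:main}.
\begin{proof}
In cases (T) and (P) the graph $H$ has maximum degree at most four. Let $G$ be its blow-up, and let $B_0=\emptyset$. Adding each $R_e$ to the set $R_v$ of one end of $e$ gives a model of $H$. The graph $G$ has $O(k^4n^2)=O(n^2\log^4n)$ vertices, and $\sxc(\CUT(G))\ge2^n$ by Proposition~\ref{prop:criterion}.

In case (P) the graph $G$ is projective-planar. Taking $n$ as large as the bound $N$ permits gives $n=\Omega(\sqrt N/\log^2N)$, which proves b).

In case (T), attach each edge block to the side in whose direction the edge runs. Then $G$ is a subgraph of the toroidal grid of side $2k^2\ell=O(n\log^2n)$, and hence a minor of every larger toroidal grid. This proves a).

In case (J), blow up the plane graph $H-p_0p_{2M}$. In this graph $p_0$ and $p_{2M}$ have degree three, so each of their blocks has an unused side. Join a new vertex $s$ to all vertices on the unused side of $B_{p_0}$, and a new vertex $t$ to all vertices on the unused side of $B_{p_{2M}}$. The graph is still planar. Add the edge $st$ to obtain $G$, and let $B_0=\{s,t\}$. Putting $s$ and $t$ into the branch sets of $p_0$ and $p_{2M}$ gives a model of $H$ as required in Proposition~\ref{prop:criterion}. The number of vertices is again $O(n^2\log^4n)$, which proves c).
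\end{proof}

\begin{remark}
In c), the cut polytope of the planar graph $G-st$ has a formulation of polynomial size, and $\CUT(G)$ has just one more coordinate. The projection onto this coordinate has the projected faces property, since its image is a segment. So the difficulty does not lie in gluing along $x_{st}$. It lies in making this one coordinate available.
\end{remark}

\section{Minor-Closed Classes}\label{sec:minors}

The structure theorem of Robertson and Seymour departs from planarity in four ways: by handles, crosscaps, apex vertices and vortices. Theorem~\ref{thm:main} shows that one handle, one crosscap, or one apex vertex of degree two already rules out small formulations. For the last of these, subdivide the edge $st$. We now show the same for one vortex of bounded depth. The graphs involved are of the kind that Thilikos and Wiederrecht \cite{TW} identified as the obstruction to counting perfect matchings efficiently.

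\begin{thm}\label{thm:vortex}
For all sufficiently large $N$, some graph $G$ with at most $N$ vertices has a drawing in the plane with all crossings on the boundary of the outer face, and satisfies $\sxc(\CUT(G))\ge2^{\Omega(\sqrt N/\log^3N)}$.
\end{thm}
\begin{proof}
Take $H$ in case (V), and remove the edges $p_ip_{i+2}$. Above the remaining grid place a second grid, with columns $0,\dots,4kM$ and rows $0,\dots,4M+1$. Join its bottom vertex in column $a$ to $p_a$, for $0\le a\le4M$. Call the resulting plane graph $H_0$, and its top vertices $q_0,\dots,q_{4kM}$.

Any vertices $q_{c_0},\dots,q_{c_{4M}}$ with $c_0<\dots<c_{4M}$ can be linked to $p_0,\dots,p_{4M}$ by disjoint paths. Path number $a$ goes down to row $a+1$, left to column $a$, and down to $p_a$.

Blow up $H_0$, and join a new vertex $q_i^*$ to the top side of each block $B_{q_i}$. Add the edges $q_i^*q_{i+2}^*$ for $i\not\equiv3\pmod4$. Drawn as equal semicircles above the new vertices, they have all their crossings on the outer face. The resulting graph $G$ has $O(k^5n^2)$ vertices.

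Let $B_0$ consist of the $q_i^*$ with $i$ even. For $0\le j<M$, form one more block from the $k$ pairs $\{q^*_{4i+1},q^*_{4i+3}\}$ with $jk\le i<(j+1)k$. Its random subset is one of these pairs, with index $i_j$ chosen uniformly and independently. Together with the sets of Lemma~\ref{lem:blowup}, this gives a $(3/k)$-spread sequence.

Put $c_{4j+a}=4i_j+a$ for $0\le a\le3$, and put $c_{4M}=4kM$. Form the model of the lower grid as before, and add to the branch set of $p_a$ all sets $R_v$, $R_e$ along path number $a$. Add the pair with index $i_j$ to the branch set of $p_{4j+1}$, which thereby becomes adjacent to the branch set of $p_{4j+3}$.

Finally, $B_0$ induces a path. Split it into subpaths, each containing exactly one $q^*_{c_a}$ with $a$ even, and add each subpath to the branch set of its $p_a$. This realizes the edges $p_ap_{a+2}$ for even $a$. We have obtained a model of $H$, and Proposition~\ref{prop:criterion} applies.
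\end{proof}

Consequently, if the cut polytopes in a minor-closed class have linear or semidefinite formulations of polynomial size, then the class must omit three graphs: a projective-planar graph, a planar graph with one added edge, and a graph with all crossings on the outer face. We do not know whether this condition is also sufficient.

On the torus the lower bound is not confined to grids. The \emph{face-width} of an embedded graph is the least number of times that a noncontractible closed curve meets the graph.

\begin{obs}
Every graph $G$ embedded in the torus with sufficiently large face-width $\rho$ satisfies $\sxc(\CUT(G))\ge2^{\Omega(\rho/\log^2\rho)}$.
\end{obs}
\begin{proof}
De Graaf and Schrijver \cite{GS} proved that for $\rho\ge5$ such a graph has the toroidal grid of side $\lfloor2\rho/3\rfloor$ as a minor. Apply Theorem~\ref{thm:main}~a).
\end{proof}

\end{document}
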